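# Rock-salt crystallization of charged hard spheres in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study equal numbers of positively and negatively charged hard spheres in $\mathbb R^3$ which interact only through the unscreened Coulomb potential. For all ratios of the two radii in an interval $[\sqrt2-1,\rho_0]$ with $\rho_0>\sqrt2-1$, we prove that rock salt is the ground state. No lattice is prescribed. The energy per ion pair of every finite or periodic configuration is at least minus the Madelung constant, and rock salt is the only periodic minimizer. A minimizing cluster of $n$ pairs is locally close to rock salt around all but $O(n^{2/3})$ ions. The proof bounds the long-range energy by the Robin constants of Voronoi cells and uses a convexity property of these constants.

## 1 Introduction and setting

### 1.1 Introduction

In the oldest model of an ionic compound, the ions are impenetrable charged spheres of two sizes. Pauling's radius ratio rule [23] predicts that a $1{:}1$ compound takes the rock-salt structure when the ratio of the radii lies between $\sqrt2-1$ and $\sqrt3-1$. The rule comes from counting contacts and comparing a few candidate structures. The underlying mathematical question is the following:

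> *If charged hard spheres may take arbitrary positions in space, does rock salt minimize their Coulomb energy?*

Born [8] asked the corresponding question for charges placed on a given cubic lattice. Bétermin and Knüpfer [5] proved his conjecture that the charges alternate, and pointed out that the problem is open when the positions are free. In this paper we answer the question above for an interval of radius ratios which starts at Pauling's critical value $\sqrt2-1$. The interval has positive length, but we do not compute its right endpoint.

We first smear each ion into the harmonic measure of its Voronoi cell with respect to the ions of opposite charge. This bounds the energy from below by a sum of Robin constants, and nothing is lost for rock salt. We then estimate the Robin constant of an arbitrary cell by an explicit sum over the neighbours, which exceeds the true value at the cube by only $0.12\%$. The gap is closed by convexity: a nearly cubic cell is an average of the cube and a more strongly deformed cell, and we apply the explicit estimate only to the latter. The small cations can crowd around an anion, so the resulting inequality does not hold cell by cell. We repair this by transferring energy from cations to anions. Finally, a second variation at the cube extends the result from the critical ratio to an interval.

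Let us describe earlier work; see [7] for a survey of crystallization. Onsager's smearing argument [21] bounds the energy per pair by $-2$, whereas the sharp constant is $-1.74756\ldots$. Bétermin, Faulhuber and Knüpfer [4] study the optimality of rock salt among charged lattices. Without a lattice assumption, ionic crystallization is known for chains [6] and for planar models with short-range forces [12]; see also [16]. In three dimensions, Flatley and Theil [11] treat one species with a decaying pair potential and a three-body term. For the one-component Coulomb gas, the optimal configuration is known in dimensions $8$ and $24$ [24], and planar results have recently been announced in [19, 22]. The three-dimensional result [18] compares Bravais lattices only. Charged hard spheres have been studied by simulation, e.g. in [15]. We know of no earlier determination of their ground state, for any ratio of the radii.

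Several of our tools are classical. Voronoi cells enter the electrostatic inequalities of Baxter [2] and Lieb and Yau [17], and also the recent work [19]. Compactly supported smearing was used for ionic lattice sums by Bertaut [3]. The convexity lemma is an instance of radial averaging [1], and our estimate for spherical caps follows Fejes Tóth [10] and Hales [13]. We use one computer-assisted theorem, due to Musin and Tarasov [20]: *among any $13$ unit vectors in $\mathbb R^3$, two make an angle of less than $57.14^\circ$.* All other numerical inequalities can be checked with a pocket calculator.

**Structure of the paper:** The rest of this section introduces the model and the Robin constant. The results are stated in Section 2 and proved in Section 3.

**Notation:** We write $B_r$ for the open ball of radius $r$ about $0$, and $Q=(-\frac12,\frac12)^3$. A *frame* is a family $(e_i)_{i\in\{\pm1,\pm2,\pm3\}}$ where $e_1,e_2,e_3$ are orthonormal and $e_{-j}=-e_j$. We set $U^\mu=\mu*|\cdot|^{-1}$, $\mathcal D(u,v)=\frac1{4\pi}\int\nabla u\cdot\nabla v$ and $\mathcal D(u)=\mathcal D(u,u)$. A subscript on $\mathcal D$ restricts the domain of integration. The letter $C$ denotes absolute constants.

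### 1.2 The model

**Definition 1.1 (Configurations).** A configuration is a locally finite set $X\subset\mathbb R^3$ with charges $q_x=\pm1$. The positive ions are the cations $c$ and the negative ones are the anions $a$. We call $X$ *$\lambda$-admissible* if
$$|c-a|\ge1,\qquad |a-a'|\ge\lambda\quad\text{for all cations $c$ and anions $a\ne a'$}.$$
We call $X$ *neutral with $n$ pairs* if it is finite with $n$ ions of each sign, or periodic under some Bravais lattice with $n$ ions of each sign per period. In the periodic case, sums over the ions are understood per period.

Non-overlapping spheres with radii $r_++r_-=1$ form a $2r_-$-admissible configuration. We will not need the hard core between cations. The value $\lambda=\sqrt2$ corresponds to $r_+/r_-=\sqrt2-1$.

**Definition 1.2 (Energy).** Let $X$ be neutral. Let $V$ be the decaying, respectively periodic, solution of $-\Delta V=4\pi\sum q_x\delta_x$. The energy is
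$$\mathcal E[X]=\frac12\sum_x q_x\lim_{z\to x}\Big(V(z)-\frac{q_x}{|z-x|}\Big).$$

For finite $X$ this is $\frac12\sum_{x\neq y}q_xq_y/|x-y|$, and for periodic $X$ it is the Ewald energy. A *rock-salt crystal* is an isometric copy of $\mathbb Z^3$ with the charges $(-1)^{k_1+k_2+k_3}$. It is $\lambda$-admissible for $\lambda\le\sqrt2$. Its energy per pair is $-M$, where $M=1.7475645\ldots$ is the Madelung constant [9].

**Definition 1.3 (Defect).** Suppose that $x+B_{1.05}$ contains exactly six ions $x+y_i$ besides the ion $x$, all of opposite charge. Then $d(x)$ is the minimum of $1$ and of $(\sum_i|y_i-e_i|^2)^{1/2}$ over all frames. In all other cases $d(x)=1$.

### 1.3 Robin constants

Let $\Omega\ni0$ be a bounded convex domain, and let $\omega$ be its harmonic measure seen from $0$. The Green function, extended by zero, is $G_\Omega=|\cdot|^{-1}-U^\omega$. The *Robin constant* is $R(\Omega)=U^\omega(0)$. It decreases as $\Omega$ grows, and $R(k\Omega)=R(\Omega)/k$, $R(B_1)=1$.

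We have $\mathcal D(U^\omega)=R(\Omega)$ and $\mathcal D(v,U^\omega)=\int v\,d\omega$. By the Cauchy–Schwarz inequality, every continuous decaying $v$ with $v(z)\ge1/|z|$ outside $\Omega$ therefore satisfies
$$R(\Omega)\le\mathcal D(v).\tag{1.1}$$

For a convex body $K$ with $0$ in its interior, let $\mathcal R(K)$ be the Robin constant of $\{z: z\cdot k<\frac12\ \forall k\in K\}$. It increases with $K$.

**Lemma 1.4 (Convexity).** *For $\theta\in[0,1]$ we have $\mathcal R((1-\theta)K_0+\theta K_1)\le(1-\theta)\mathcal R(K_0)+\theta\mathcal R(K_1)$.*

*Proof.* By the Kelvin transform, $\mathcal R(K)$ is the capacity of the star-shaped set $F_K$ with radial function $2h_K$, where $h_K$ is the support function. Let $u$ be the equilibrium potential of $F_K$. By comparison with dilates and the strong maximum principle, $z\cdot\nabla u<0$ outside $F_K$. So the level sets $\{u=t\}$, $0<t<1$, are smooth radial graphs $\varrho(t,\cdot)>2h_K$ over $S^2$, and
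$$\int_{\{u<t_0\}}|\nabla u|^2=\int_0^{t_0}\!\!\int_{S^2}\frac{\varrho^2+|\nabla_{S^2}\varrho|^2}{-\partial_t\varrho}.$$
The right-hand side is convex in $\varrho$. Let $u_\theta$ be the function whose level sets are given by $(1-\theta)\varrho_0+\theta\varrho_1$. Since $h_K$ is linear in $K$, the function $\min(1,u_\theta/t_0)$ is admissible for the capacity of $F_{(1-\theta)K_0+\theta K_1}$. Now let $t_0\to1$. ∎

For a locally finite set $Y\subset\mathbb R^3\setminus\{0\}$ we define
$$P(Y)=\{z\in B_1:|z|<|z-y|\ \ \forall y\in Y\},\qquad R(Y)=R(P(Y)).$$
Then $R(Y)=\mathcal R(K)$, where $K$ is the convex hull of $\overline B_{1/2}$ and the points $y/|y|^2$. For an ion $x$ we set $Y_x=\{y-x:y\in X,\ q_y=-q_x\}$ and $R_x=R(Y_x)$. Since $P(Y_x)\supset B_{1/2}$, we have $R_x\le2$.

## 2 Statement of main results

**Theorem 2.1 (Sharp lower bound).** *There are $\lambda_0<\sqrt2$ and $c_*>0$ with the following property. If $\lambda\in[\lambda_0,\sqrt2]$ and $X$ is $\lambda$-admissible and neutral with $n$ pairs, finite or periodic, then*
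$$\mathcal E[X]\ \ge\ -Mn+c_*\sum_x d(x)^2 .$$

In terms of radii, this covers $\sqrt2-1\le r_+/r_-\le\rho_0:=2/\lambda_0-1$. The next two results describe the ground states.

**Theorem 2.2 (Periodic ground states).** *Let $\lambda\in[\lambda_0,\sqrt2]$. Among all periodic neutral $\lambda$-admissible configurations, with arbitrary period lattice and arbitrary $n$, the energy per pair is minimized exactly by the rock-salt crystals.*

**Theorem 2.3 (Finite clusters).** *Let $\lambda\in[\lambda_0,\sqrt2]$.*

1. *The infimum $E_n$ of the energy over finite $\lambda$-admissible configurations with $n$ pairs satisfies $-Mn\le E_n\le-Mn+Cn^{2/3}$.*
2. *For $r,\varepsilon>0$ there is $C'=C'(r,\varepsilon,\lambda)$ such that every such configuration has the following property. For all but $C'(\mathcal E[X]+Mn)$ ions $x$, it agrees in $x+B_r$ with a rock-salt crystal after each ion is moved by at most $\varepsilon$.*

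In particular, a minimizing cluster has only $O(n^{2/3})$ exceptional ions, which is the order of its surface.

**Remark 2.4 (Range of radii).** Some restriction on $\lambda$ is necessary. For $\lambda>\sqrt2$, the rock-salt crystal with unit spacing is not admissible. For $\lambda<1.164$, the caesium chloride structure, whose Madelung constant is $1.7626\ldots$, has lower energy. We do not determine the largest interval on which the theorems hold.

## 3 Proofs

In Sections 3.3–3.5 we take $\lambda=\sqrt2$. Smaller values are treated in Sections 3.6 and 3.7.

### 3.1 Reduction to cells

We call a cation *crowded* if another cation lies within distance $0.4$. We set $\beta_c=\frac12$ if $c$ is crowded and $\beta_c=0$ otherwise.

**Lemma 3.1 (Electrostatic inequality).** *We have $R(Q)=M$, and every neutral admissible $X$ satisfies*
$$2\mathcal E[X]\ge-\sum_xR_x+\sum_c\beta_c .$$

*Proof.* Let $\Omega_x\ni x$ be convex domains such that ions of opposite charge have disjoint domains. Let $G_x$ and $\omega_x$ be the Green function and the harmonic measure with pole $x$. Put $\omega=\sum q_x\omega_x$ and $\Phi=\sum q_xG_x$, so that $V=U^\omega+\Phi$. In the periodic case this holds up to a constant, which drops out by neutrality. We have
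$$\sum_x q_xU^\omega(x)=\int V\,d\omega=\int U^\omega d\omega+\int\Phi\,d\omega.$$
If $q_y=-q_x$, then $G_y$ vanishes on $\overline\Omega_x$. Hence
$$2\mathcal E[X]=\int U^\omega d\omega-\sum_xR(\Omega_x-x)+\sum_x\sum_{y\ne x,\ q_y=q_x}\Big(G_y(x)+\int G_y\,d\omega_x\Big).\tag{3.1}$$
The first term and all terms of the double sum are nonnegative.

For rock salt and $\Omega_x=x+Q$, both $\omega$ and the double sum vanish. This gives $R(Q)=M$. In general we take $\Omega_x=x+P(Y_x)$. This domain contains $x+B_{1/2}$, so $G_{c'}(c)\ge1/|c-c'|-2\ge\frac12$ when $|c-c'|\le0.4$. ∎

### 3.2 Upper bounds for the Robin constant

We fix the constants
$$A=\frac12+\frac\pi{12},\qquad m=\frac{12}{10-\pi}=1.749677\ldots,\qquad\kappa=m-M\in(0.002112,\,0.002113).$$
Let $p(r)=m$ on $[0,1-A]$, $p(r)=m\sin3(A-r)$ on $[1-A,A]$, and $p(r)=0$ for $r>A$. Put $\psi(r)=\int_r^\infty p$ and $\varphi(r)=\psi(r)/r$.

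Since $\psi(0)=1$, the function $\sigma(z)=-p'(|z|)/(4\pi|z|)$ is a probability density. By Newton's theorem,
$$U^\sigma(z)=|z|^{-1}-\varphi(|z|),\qquad\mathcal D(U^\sigma)=\int_0^\infty p^2=\frac{m^2}2 .$$

For $r=|y|>A$ let $w(r)=\int\varphi(|z|)\sigma(z-y)\,dz$. Averaging over spheres gives $rw(r)=\frac12\int_0^A p(t)\psi(r-t)\,dt$. Thus $w$ is convex and decreasing, it vanishes for $r\ge2A$, and $0\le(rw)''\le m^2/2$. For $1\le r\le2A$ and $\ell=3(2A-r)$ we obtain
$$rw(r)=\frac{m^2}{18}\Big(1-\cos\ell-\frac\ell2\sin\ell\Big),\qquad(rw)''=\frac{m^2}4\,\ell\sin\ell .$$
With $w_1=w(1)=0.036498\ldots$, it follows that
$$\frac{m^2}2+6w_1=m,\qquad w'(1)=-\frac m6,\qquad w''\le1.786\ \text{ on }[1,\infty).\tag{3.2}$$
The function $W(\zeta)=w(1/\zeta)$ satisfies $W'(1)=m/6$ and $W''=r^3(rw)''$ at $r=1/\zeta$. Since $\ell r^3\le1.71$ for $r\geq1$,
$$0\le W''\le1.31\ \text{ for }\zeta\le1,\qquad0\le W''\le m^2/2\ \text{ for }1\le\zeta<1/A.\tag{3.3}$$

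We define
$$s(Y)=6w_1-\sum_{y\in Y}w(|y|),\qquad s_x=s(Y_x),$$
and
$$\Lambda(z,\varrho)=2\sigma(z)\varphi(\varrho)+\frac{\varphi'(\varrho)^2}{4\pi},\qquad J(y,y')=\int\Lambda\big(z,\max(|z|,|z-y|,|z-y'|)\big)\,dz .$$
The function $\Lambda$ is nonnegative and nonincreasing in $\varrho$.

**Lemma 3.2 (Pair bound).** *Suppose that $|y|>A$ for all $y\in Y$, and let $F$ be the edge set of a forest on $Y$, possibly empty. Then*
$$R(Y)\le R(P(Y)\cap B_A)\le M+\kappa-s(Y)-\sum_{\{y,y'\}\in F}J(y,y').$$

*Proof.* Let $\varrho_y(z)=\max(|z|,|z-y|)$ and $h_y=\varphi(\varrho_y)$. Outside $P(Y)\cap B_A$ we have $U^\sigma+\max_yh_y=1/|z|$. Also $|\nabla\min_y\varrho_y|=1$ almost everywhere. So (1.1) bounds the Robin constant by
$$\frac{m^2}2+\int\max_y\Lambda(z,\varrho_y(z))\,dz .$$
The maximum of nonnegative numbers is at most their sum minus the sum of the pairwise minima along the edges of a forest. This is the pointwise form of Hunter's inequality [14], and it follows by removing leaves. In view of (3.2), it remains to show that $2\int h_y\sigma+\mathcal D(h_y)=w(|y|)$.

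Write $h=h_y$, $\varphi_0=\varphi(|\cdot|)$, $\varphi_y=\varphi(|\cdot-y|)$ and $\sigma_y=\sigma(\cdot-y)$. We have $-\Delta\varphi_0=4\pi(\delta_0-\sigma)$, and $h=\varphi_y$ wherever $h\ne\varphi_0$. Therefore
$$\mathcal D(h)=\mathcal D(h,\varphi_0)-\mathcal D(\varphi_y,\varphi_0-h)=-\int h\sigma+\int(\varphi_0-h)\sigma_y .$$
By symmetry $\int h\sigma_y=\int h\sigma$, and the claim follows. ∎

The next estimate will penalize two cations whose octahedra share a face.

**Lemma 3.3 (Overlap).** *Let $0\le D\le\frac1{29}$. Suppose that $|y|^2,|y'|^2\in[1,1+2.03D]$ and $1.14\le|y-y'|^2\le\frac43+1.36D$. Then $3J(y,y')\ge\kappa(1.14-29D)$.*

*Proof.* The triangle $0,y,y'$ is acute. Its squared circumradius is therefore the maximum of $\sum_{i<j}\alpha_i\alpha_j\ell_{ij}^2$ over barycentric coordinates $\alpha$, where the $\ell_{ij}$ are the side lengths. So the circumradius lies between $0.591$ and $\varrho_+=\sqrt{3/8}+0.56D$. Put $L=A-\varrho_+$, so that $0.1494-0.56D\le L\le0.15$.

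Take cylindrical coordinates $(t,h)$ about the normal through the circumcentre. The distances from $z$ to the three vertices are at most $\varrho(z)=((\varrho_++t)^2+h^2)^{1/2}$. On $\{\varrho\le A\}$ we have $0.44\le|z|\le A$, and hence
$$4\pi\sigma(z)=\frac{3m\cos3(A-|z|)}{|z|}\ge6.77.$$
For $\xi=A-\varrho\in[0,0.15]$, Taylor's formula gives
$$\varphi(\varrho)\ge3.445\,\xi^2(1+1.15\xi),\qquad|\varphi'(\varrho)|\ge6.89\,\xi(1+1.69\xi).$$
Hence $4\pi\Lambda\ge94\xi^2+214\xi^3$.

The set $\{\varrho\le r\}$ contains $\{t\le(r-\varrho_+)(1-h^2/h_0^2)\}$ with $h_0^2=r^2-\varrho_+^2$. So its volume is at least $\frac{16\pi}{15}\cdot1.106\,(r-\varrho_+)^{5/2}$. It follows that
$$J\ge\frac4{15}\cdot1.106\int_0^L(188\xi+642\xi^2)(L-\xi)^{5/2}d\xi\ge0.2949\,(11.93+14.82L)L^{9/2}.$$
At $L=0.1494$, the right-hand side exceeds $0.000803>1.14\kappa/3$. Lowering $L$ by $0.56D$ multiplies it by at least $1-21D$. ∎

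At the cube, the pair bound is too large by $\kappa$. Convexity removes this loss.

**Lemma 3.4 (Interpolation).** *Let $Y$ contain six points $(1+\varepsilon_i)u_i$ with $|u_i|=1$ and $\varepsilon_i\ge0$. Let $T^2=\sum|u_i-e_i|^2$ for some frame. Suppose that $\theta\in[0,1]$ satisfies*
$$\theta^2\ge74T^2+313\sum\varepsilon_i^2,\qquad\frac1{|y|}\le\frac1{\sqrt3}+0.078\,\theta\quad\text{for all other }y\in Y.$$
*Then $R(Y)\le M+\kappa-s(Y)-(1-\theta)^2\kappa$.*

*Proof.* By continuity we may assume $\theta>0$. Put
$$\zeta_i=\frac1{1+\varepsilon_i},\qquad z_i=e_i+\frac{\zeta_iu_i-e_i}\theta,\qquad\zeta_i'=1-\frac{1-\zeta_i}\theta.$$
Then
$$|z_i|^2=\zeta_i'^2+\zeta_i(1-\theta)|u_i-e_i|^2/\theta^2,\qquad0.943\le\zeta_i'\le|z_i|\le1.007 .$$

Let $K_0$ be the convex hull of the $e_i$. It contains $B_{1/\sqrt3}$, and $\mathcal R(K_0)=M$. Let $K_1$ be the convex hull of the $z_i$ and $\overline B_{1/(2A)}$. Since $1/(2A)>1/\sqrt3+0.078$, the body $(1-\theta)K_0+\theta K_1$ contains $\overline B_{1/2}$ and all the points $y/|y|^2$. Moreover, only the six given points contribute to $s(Y)$. Lemmas 1.4 and 3.2 yield
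$$R(Y)\le M+\theta\kappa+\theta\sum_i\big(W(|z_i|)-w_1\big).$$

By (3.3), $W'(\zeta)/(2\zeta)\le0.155$ on $[0.943,1.007]$. Using this and $\zeta_i=\theta\zeta_i'+(1-\theta)$, we find
$$\theta\big(W(|z_i|)-W(\zeta_i')\big)\le0.155\,\tfrac{1-\theta}\theta|u_i-e_i|^2,$$
$$\theta\big(W(\zeta_i')-w_1\big)\le W(\zeta_i)-w_1+0.66\,\tfrac{1-\theta}\theta\varepsilon_i^2 .$$
Finally, $0.155T^2+0.66\sum\varepsilon_i^2\le\kappa\theta^2$. Hence $R(Y)\le M-s(Y)+\theta\kappa+(1-\theta)\theta\kappa$. ∎

### 3.3 The neighbourhood of a cation

Let $X$ be $\sqrt2$-admissible.

**Lemma 3.5 (Six close anions).** *For every cation, $s_c\ge0$. If there are no six anions with $\sum(|a-c|-1)\le0.03$, then $2s_c\ge7.15\kappa$.*

*Proof.* Write the points of $Y_c$ as $(1+\varepsilon_i)u_i$. Only those with $\varepsilon_i\le2A-1=\pi/6$ matter. With $t=\varepsilon_i+\varepsilon_j$, the separation of the anions gives
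$$u_i\cdot u_j\le\frac{2t+t^2}{2+2t}\le\sin t\le t.\tag{3.4}$$
So the spherical caps with centres $u_i$ and radii $\alpha_i=\pi/4-\varepsilon_i$ do not overlap. We claim that
$$\sum_i\gamma(\varepsilon_i)\le6,\qquad\text{where }\gamma(\varepsilon)=\frac{\cos\frac\pi{12}-\cos(\frac\pi4-\varepsilon)}{\sin\frac\pi{12}}.\tag{3.5}$$

As long as the $u_i$ lie in a closed hemisphere, we add a cap of radius $\pi/4$ at the opposite pole. We may thus assume that the polyhedron $\bigcap_i\{z\cdot u_i\le\cos\alpha_i\}$ is bounded. Its $i$-th facet projects radially to a convex spherical $k_i$-gon which contains the $i$-th cap. Such a polygon has at least the area of the regular circumscribed one [10, 13], namely
$$S(\alpha,k)=2\pi-2k\arcsin(\cos\alpha\sin\tfrac\pi k).$$
Euler's formula gives $\sum(k_i-6)\le-12$. So (3.5) follows from
$$S(\tfrac\pi4-\varepsilon,k)+0.11(k-6)\ge(\tfrac{2\pi}3-0.22)\gamma(\varepsilon).$$
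The left-hand side is concave in $\cos\alpha$ and the right-hand side is affine. It is therefore enough to check the two endpoints:

- For $\alpha=\pi/4$ and $k=3,4,5,6$, the values of $S$ are $2.328\ldots$, $2\pi/3$, $1.996\ldots$, $1.946\ldots$. For all $k$ we have $S>1.84$.
- For $\alpha=\pi/12$ and $k=3,4$, the values are $0.337\ldots$ and $0.268\ldots$. For all $k$ we have $S>0.21$.

This proves (3.5).

The function $\gamma$ is convex, so $\gamma\ge\max(1-2.74\varepsilon,\frac\pi6-\varepsilon)$. The function $f(\varepsilon)=w(1+\varepsilon)/w_1$ is convex, with $f(0.03)<0.7814$, $f(0.1)<0.413$ and $f(0.3)<0.0294$. Hence
$$f\le1-5.87\varepsilon\ \text{ on }[0,0.1],\qquad f\le0.57\gamma\ \text{ on }[0.1,\tfrac\pi6],\qquad f\le0.132\gamma\ \text{ on }[0.3,\tfrac\pi6].$$

Let $k$ be the number of indices with $\varepsilon_i\le0.1$, and let $\delta$ be the sum of these $\varepsilon_i$. By (3.5), the remaining indices satisfy $0\le\sum\gamma\le6-k+2.74\delta$. Thus
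$$s_c/w_1\ge0.43(6-k)+4.3\delta .$$
This is at least $0.43$ if $k\le5$. If $k\ge7$, it is at least $1$, because then $\delta\ge(k-6)/2.74$. If $k=6$, it is nonnegative, and at least $0.215$ for $\delta\ge0.05$.

It remains to treat $k=6$ and $0.03\le\delta\le0.05$. The remaining indices then have $\gamma\le0.137$, hence $\varepsilon>0.3$. As $1-f$ is concave,
$$s_c/w_1\ge1-f(\delta)-0.362\delta\ge0.207.$$
We conclude with $0.207w_1>3.575\kappa$. ∎

**Lemma 3.6 (Rigidity of the octahedron).** *Let $u_{\pm1},u_{\pm2},u_{\pm3}$ be unit vectors with $|u_j+u_{-j}|\le\frac14$. For $1\le j<k\le3$, let $\Gamma_{jk}$ bound the sum of the positive parts of the four numbers $u_{\pm j}\cdot u_{\pm k}$. If $\Gamma=(\sum\Gamma_{jk}^2)^{1/2}\le0.085$, then some frame satisfies $T=(\sum|u_i-e_i|^2)^{1/2}\le1.1\,\Gamma$.*

*Proof.* Write $u_{\pm j}=\pm n_j+v_j$, so that $n_j\perp v_j$. Put
$$V^2=\sum_j|v_j|^2,\quad Z_1^2=\sum_{j<k}(n_j\cdot n_k)^2,\quad Z_2^2=\sum_{j\ne k}(n_j\cdot v_k)^2,\quad Z^2=Z_1^2+Z_2^2 .$$
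The four numbers $u_{\pm j}\cdot u_{\pm k}$ have mean $b=v_j\cdot v_k$, so their negative parts sum to at most $\Gamma_{jk}+4|b|$. Computing their variance, we get
$$4\big[(n_j\cdot n_k)^2+(n_j\cdot v_k)^2+(n_k\cdot v_j)^2\big]\le\Gamma_{jk}^2+(\Gamma_{jk}+4|b|)^2-4b^2\le2(\Gamma_{jk}+2.5|b|)^2 .$$
Therefore $Z\le\Gamma/\sqrt2+1.021V^2$.

Let $N$ be the matrix with columns $n_j$, and let $\nu$ be the least eigenvalue of $N^TN$. Then
$$\nu\ge1-V^2-\tfrac2{\sqrt3}Z_1,\qquad\nu V^2\le Z_2^2.$$
From $V^2\le\frac3{64}$ we get $Z\le0.108$, $\nu\ge0.828$ and $V\le1.1Z\le0.0662+1.124V^2$. Since $V\le0.217$, the last inequality forces $V\le0.0735$. Consequently $Z\le1.09\,\Gamma/\sqrt2$.

Let $e_1,e_2,e_3$ be the columns of the orthogonal polar factor of $N$. Then
$$2\sum_j|n_j-e_j|^2\le\frac{2(2Z_1^2+V^4)}{(1+\sqrt\nu)^2}\le1.1Z_1^2+0.55V^4,$$
$$2V^2\le2Z_2^2+2V^4+2.31Z_1V^2\le2Z_2^2+0.9Z_1^2+3.49V^4 .$$
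Adding these, we obtain $T^2\le2Z^2+4.04V^4\le2.027Z^2\le1.21\,\Gamma^2$. ∎

For $\bar y=\sum\alpha_iy_i$ with $\alpha_i\ge0$ and $\sum\alpha_i=1$, and for any point $o$, we have
$$\sum_i\alpha_i|o-y_i|^2=|o-\bar y|^2+\sum_{i<j}\alpha_i\alpha_j|y_i-y_j|^2.\tag{3.6}$$
Suppose that a segment $[o,z]$ meets a triangle with sides at most $\ell$, whose vertices are at distance at least $\varrho_1$ from $o$ and at least $\varrho_2$ from $z$. Then (3.6) gives
$$|z-o|\ge\sqrt{\varrho_1^2-\ell^2/3}+\sqrt{\varrho_2^2-\ell^2/3}.\tag{3.7}$$

We call a cation $c$ *regular* if it is not crowded and there are six anions, its *vertices*, such that
$$\delta_c:=\sum_a\varepsilon_{ca}\le0.03,\qquad\varepsilon_{ca}:=|a-c|-1.$$
The *stretch* of a pair of anions is $\chi(a,a')=\frac12|a-a'|^2-1\ge0$.

**Lemma 3.7 (Regular cations).** *Let $c$ be regular and $\delta=\delta_c$.*

1. *The vertices can be labelled $c+y_i$ so that $\sum|y_i-e_i|^2\le11\delta^2<0.01$ for some frame. We accordingly speak of the edges, faces, diagonals and equatorial squares of the octahedron of $c$.*
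2. *The stretches of the four edges of an equatorial square sum to at most $2\delta+12\delta^2\le2.36\delta$. The squared diagonals lie in $[3.98,4.13]$.*
3. *The octahedron contains no further ion. All other anions are at distance at least $\sqrt3-2.11\delta$ from $c$, and all other cations at distance at least $1.069$.*
4. *$R_c-s_c\le M-211.8\,\kappa\delta$.*

*Proof.* (1) By (3.4), the six directions have scalar products at most $0.03$. Fix one of them, $u$, and write the others as $h_ju+v_j$ with $v_j\perp u$. For some pair we have $v_j\cdot v_k\ge\cos72^\circ|v_j||v_k|$, say with $|v_j|\le|v_k|$. Then
$$0.309|v_j||v_k|+h_jh_k\le0.03,\qquad h_jh_k\ge-0.03.$$
This gives successively $|v_j|^2\le0.195$, $h_j\le-0.89$, $|h_k|\le0.034$ and $|v_j|\le0.195$. So each direction has a partner within distance $0.2$ of its antipode, and the partner is unique by (3.4).

Lemma 3.6 now applies with $\Gamma_{jk}=2(\varepsilon_j+\varepsilon_{-j}+\varepsilon_k+\varepsilon_{-k})$. Here $\Gamma^2\le8\delta^2$, so $T^2\le9.68\delta^2$. Finally, $\sum|y_i-e_i|^2\le\delta^2+1.03T^2$.

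(2) The sum of the four stretches equals
$$\sum_{i=\pm j,\pm k}(|y_i|^2-1)-(y_j+y_{-j})\cdot(y_k+y_{-k}),$$
and (1) bounds the last term by $11\delta^2$. The bounds for the diagonals follow from (1) and the parallelogram law.

(3) By (1) and homotopy invariance of the degree, every ray from $c$ meets one of the eight faces. Suppose that a point $z$ in the convex hull of the vertices is at distance at least $1$ from all of them. Applying (3.6) with $o=z$ and with $o=c$ gives $|z-c|^2\le0.061$. So $z$ is not an anion, and it is not another cation because $c$ is not crowded.

Hence for every other ion $z$, the segment $[c,z]$ meets a face. We apply (3.7) with $\ell^2=2+4.72\delta$, $\varrho_1=1$, and $\varrho_2=\sqrt2$ or $1$. The resulting bounds are concave in $\delta$, so it suffices to evaluate them at $\delta=0$ and $\delta=0.03$.

(4) By (3), the other anions satisfy $1/|y|\le1/\sqrt3+0.74\delta$. So Lemma 3.4 applies with $\theta=32.1\delta$ and gives
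$$R_c\le M-s_c+\kappa(64.2\delta-1030\delta^2).$$
By (3.2), $2s_c\ge\frac m3\delta-1.786\delta^2\ge\kappa(276\delta-846\delta^2)$. ∎

### 3.4 The neighbourhood of an anion

The cations around an anion need not be separated, so we control them through their octahedra. For an anion $a$, let $n_a$ be the number of regular cations which have $a$ as a vertex. Let $D_a$ be the sum of their $\delta_c$.

**Lemma 3.8 (At most six octahedra).**

1. *The common vertices of two regular cations, if any, form a vertex, an edge or a face of both.*
2. *No edge belongs to three regular cations.*
3. *We have $n_a\le6$. If $n_a=6$, there are exactly twelve anions $b$ with $0<|b-a|^2\le2.142$, and each segment $ab$ is an edge of exactly two of the six cations.*

*Proof.* (1) Edges have squared length at most $2.142$. So a diagonal of one octahedron with both endpoints in the other is a diagonal of both. Both cations would then be within $0.08$ of its midpoint, which is impossible.

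(2) Each octahedron containing the edge has two further vertices adjacent to both endpoints. We call them its apexes. By Lemma 3.7(2), the squared distance of an apex from the line of the edge lies in $[1.46,1.65]$. Its axial coordinate, measured from the midpoint, is at most $0.051$ in absolute value.

By the law of cosines, distinct apexes differ in azimuth by at least $66^\circ$, and the two apexes of one octahedron differ by between $101^\circ$ and $115^\circ$. The latter are therefore consecutive in the cyclic order. By (1), three octahedra would occupy three distinct gaps. The remaining angle would lie between $15^\circ$ and $57^\circ$, but it must be $0$ or at least $66^\circ$.

(3) Two such anions $b$ subtend at $a$ an angle of at least $\arccos(1-1/2.142)>57.7^\circ$. By [20] there are at most twelve of them. Each cation has four edges at $a$, so $4n_a\le24$ by (2). ∎

Two regular cations form an *edge pair* if they have exactly two common vertices, and a *face pair* if they have three. We write $\eta(x,y)=\frac12(|x-y|^2-1)$. For any four points and $E=c+c'-a-a'$, expanding the squares gives
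$$(c-a)\cdot(c'-a)=\chi(a,a')-\eta(c,a')-\eta(c',a')+\tfrac12|E|^2.\tag{3.8}$$

**Lemma 3.9 (Edge pairs are almost parallelograms).** *Let $c,c'$ be an edge pair with common vertices $a,a'$, and suppose that $\bar\delta=\delta_c+\delta_{c'}\le\frac1{29}$. Then $|E|\le6.4\,\bar\delta$.*

*Proof.* Take $c=0$, $a=y_1$, $a'=y_2$, so that $c'=y_1+y_2+E$. Put $q=\frac12|E|^2$. Then
$$E\cdot y_1=\eta(c',a')-\eta(c,a)-q,\qquad E\cdot y_2=\eta(c',a)-\eta(c,a')-q .$$
Choose $i=\pm3$ with $E\cdot e_i\ge0$. The anion $y_i$ is not a vertex of $c'$, so $|c'-y_i|^2\ge3-7.31\delta_{c'}$ by Lemma 3.7(3). Expanding this inequality and dropping nonpositive terms, we get
$$E\cdot y_i+q\le\chi(y_1,y_i)+\chi(y_2,y_i)+\eta(c',a)+\eta(c',a')+3.66\,\delta_{c'}\le B:=4.72\,\bar\delta .$$

By Lemma 3.7(1), the vector $(E\cdot y_1,E\cdot y_2,E\cdot y_i)$ differs from $(E\cdot e_1,E\cdot e_2,E\cdot e_i)$ by at most $0.1|E|$. First, this gives $q\le B+0.1|E|$, and hence $|E|\le0.68$. Second, it gives
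$$0.9|E|\le1.015\,\bar\delta+\sqrt{2q^2+(B-q)_+^2}\le1.015\,\bar\delta+\max(B,1.5q).$$
Since $1.5q\le0.51|E|$, the claim follows. ∎

We call an anion *octahedral* if $n_a=6$, $D_a\le\frac1{29}$, and its six cations contain no face pair.

**Proposition 3.10 (Anions).** *Let $n_a=6$ and $D=D_a\le\frac1{29}$.*

1. *If $a$ is not octahedral, then $R_a+s_a\le M+\kappa(29D-0.14)$.*
2. *If $a$ is octahedral, then $R_a+s_a\le M+\kappa(29D+35.4\sum_c\varepsilon_{ca})$. Moreover, the six vectors $c-a$ are within $CD$ of a frame, and all other cations are at distance at least $\sqrt3-2.11D$ from $a$.*

*Proof.* By (3.8) and Lemma 3.9, every edge pair among the six cations satisfies
$$|E|\le0.221,\qquad-0.04\le(c-a)\cdot(c'-a)\le0.1.\tag{3.9}$$

(1) We first show that no cation $x$ among the six forms edge pairs with both members of a face pair $c,c'$. Suppose it does, and let $\{a,b,b'\}$ be the common face. By Lemma 3.8(2), $x$ shares with $c$ an edge from $a$ to the vertex opposite $b$ or $b'$, say $b$. By (3.9) and Lemma 3.7(1),
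$$|(x-a)+(b-c)|\le0.221+0.142.$$
The same bound holds for $(x-a)+(b''-c')$ with some $b''\in\{b,b'\}$. Hence $|(b-b'')+(c'-c)|\le0.73$. This contradicts $|c-c'|\ge1.069$ if $b''=b$. It is also impossible if $b''=b'$, because $|(b-b')\cdot(c'-c)|\le0.04$.

Next we show that each of the six cations lies in a face pair. Suppose that some $x$ does not. By Lemma 3.8(3), it forms edge pairs with four of the other five. By the previous step, the fifth belongs to every face pair. A face pair uses two of the four edges at $a$ of each member, so there are only one or two face pairs.

If there is one, the four cations outside it form edge pairs with each other. If there are two, the same holds for the three cations outside them together with one of the two non-common members. In both cases (3.9) gives four vectors in $\mathbb R^3$ with a strictly diagonally dominant Gram matrix, which is impossible.

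The graph of face pairs thus has no isolated vertex, so it contains a forest with three edges. Let $c,c'$ be a face pair and $o$ the centroid of the common face. By (3.6), $|c-o|^2\le\frac13+0.68\delta_c$, and similarly for $c'$. Hence $1.14\le|c-c'|^2\le\frac43+1.36D$. Lemmas 3.2 and 3.3 now give (1).

(2) Each cation forms edge pairs with all but one of the others. We label them $c_{\pm1},c_{\pm2},c_{\pm3}$ so that the exceptional pairs are $c_j,c_{-j}$. Suppose that $c',c''$ share with $c$ the edges from $a$ to two opposite vertices of $c$. Then
$$|(c'-a)+(c''-a)|\le\sqrt{22}\,\delta_c+6.4(2\delta_c+\delta_{c'}+\delta_{c''})\le0.6 .$$
By (3.9), $c',c''$ is then an exceptional pair. Conversely, an exceptional pair arises in this way from each of the other four cations $c$. Choosing the one with the least $\delta_c$ improves the bound to $6.4D<\frac14$. The same bound holds for the normalized vectors.

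Put $D_j=\delta_{c_j}+\delta_{c_{-j}}$, and arrange that $D_1\ge D_2\ge D_3$. The two edges which $c_k$ shares with $c_{\pm j}$ lie in one equatorial square of $c_k$, and likewise for $c_{-k}$. By (3.8) and Lemmas 3.7(2) and 3.9, we may apply Lemma 3.6 with
$$\Gamma_{jk}=2D_k+12D_k^2+41(D_j^2+D_jD_k+D_k^2),\qquad j<k .$$
The quantity $\Gamma$ is convex in $(D_1,D_2,D_3)$. At the extreme points $(D,0,0)$, $(\frac D2,\frac D2,0)$ and $(\frac D3,\frac D3,\frac D3)$, the ratio $\Gamma/D$ is at most
$$58D,\qquad\sqrt{(1+33.75D)^2+210.2D^2},\qquad1.155+26D,$$
respectively. For $D\le\frac1{29}$, each of these is at most $1.155+31D$. Thus $\Gamma\le0.077$. With $t=29D\le1$, we obtain a frame such that
$$\sqrt{74}\,T\le\theta_1:=0.38t+0.35t^2 .$$

We turn to the other cations. In this frame, the twelve anions of Lemma 3.8(3) lie within $0.4$ of the points $a+e_i+e_j$, $i\ne\pm j$. The six vertices opposite to $a$ lie within $0.4$ of the points $a+2e_i$. These $18$ anions span a closed surface of $32$ triangles: the $24$ faces of the six octahedra which do not contain $a$, and one further triangle in each octant. The surface is a deformation of $\{z:\sum_{j=1}^3|(z-a)\cdot e_j|=2\}$ which avoids $a$, so it meets every ray from $a$. All its sides are edges of the six octahedra.

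The convex hull of $a$ and one of these triangles either lies in one of the octahedra, or is a tetrahedron with squared edges at most $2.142$. By (3.6), every point of such a tetrahedron is within distance less than $1$ of a vertex. Together with Lemma 3.7(3), this shows that for any other cation $z$, the segment $[a,z]$ meets one of the triangles. Now (3.7) with $\varrho_1=\sqrt2$ and $\varrho_2=1$ gives $|z-a|\ge\sqrt3-2.11\max\delta_c$. In particular,
$$1/|z-a|\le1/\sqrt3+0.74D\le1/\sqrt3+0.078\,\theta_1.$$

Let $\theta=\min(1,\theta_1+17.7\sum_c\varepsilon_{ca})$. We use Lemma 3.4 if $\theta<1$ and Lemma 3.2 if $\theta=1$. This gives
$$R_a+s_a\le M+\kappa-\kappa(1-\theta_1)^2+35.4\,\kappa\sum_c\varepsilon_{ca}.$$
Finally,
$$(1-\theta_1)^2-(1-t)=t\,(0.24-0.5556t+0.266t^2+0.1225t^3)\ge0,$$
as one sees by replacing $t^2$ and $t^3$ with their tangents at $t=0.7$. ∎

### 3.5 The critical radius ratio

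A *bond* is a pair $(c,a)$ consisting of a regular cation and one of its vertices. We define the transfers
$$t_{ca}=\begin{cases}w(|c-a|)+\kappa\,(29.2\,\delta_c+35.4\,\varepsilon_{ca}-1.02)&\text{for a bond},\\ w(|c-a|)&\text{otherwise.}\end{cases}$$
With $\mu=w_1-1.02\kappa$, we set
$$\Psi_c=R_c-M-\beta_c+\sum_at_{ca}-6\mu,\qquad\Psi_a=R_a-M-\sum_ct_{ca}+6\mu .$$
Let $\Delta_x=\delta_x$ for regular cations, $\Delta_x=D_x$ for octahedral anions, and $\Delta_x=1$ for all other ions.

**Proposition 3.11 (Local inequality).** *Every ion satisfies $\Psi_x\le-c_0\Delta_x$, where $c_0=\kappa/150$.*

*Proof.* For a regular cation, Lemma 3.7(4) gives
$$\Psi_c=R_c-M-s_c+210.6\,\kappa\delta_c\le-1.2\,\kappa\delta_c.$$
For any other cation, Lemmas 3.2 and 3.5 give $\Psi_c\le7.12\kappa-2s_c-\beta_c\le-0.03\kappa$.

For an anion we have
$$\Psi_a=R_a+s_a-M+1.02\kappa(n_a-6)-\kappa\Big(29.2D_a+35.4\sum_c\varepsilon_{ca}\Big),$$
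where the sum runs over its bonds. By Lemma 3.2, this is at most $-0.02\kappa$ if $n_a\le5$, and at most $-\kappa/145$ if $n_a=6$ and $D_a>\frac1{29}$. In the remaining cases, Proposition 3.10 bounds it by $-0.14\kappa$ or by $-0.2\kappa D_a$. ∎

For neutral $X$, the transfers and the terms $6\mu$ cancel in $\sum_x\Psi_x$. Lemma 3.1 therefore gives $\mathcal E[X]\ge-Mn$ for $\lambda=\sqrt2$.

### 3.6 Second variation at the cube

For $\lambda<\sqrt2$, an octahedron can be sheared without lengthening its bonds. We therefore need to know that tilting the faces of the cube lowers its Robin constant.

**Lemma 3.12.** *There are $c_1,\tau_0>0$ with the following property. Let $Y$ contain six points $y_i=(1+\varepsilon_i)u_i$ with $|u_i|=1$ and $\varepsilon_i\ge0$. Suppose that the minimum $\tau$ of $(\sum|y_i-e_i|^2)^{1/2}$ over all frames is at most $\tau_0$. Suppose also that the other points satisfy $|y|\ge\sqrt3-\xi$, where $0\le\xi\le\tau_0$. Then*
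$$R(Y)\le M-\frac14\sum_i\varepsilon_i-c_1\tau^2+C\xi^3 .$$

*Proof. Step 1: Expansion.* We choose the frame which minimizes $\sum|u_i-e_i|^2$, and use it as the coordinate frame. Let $t_i$ be the component of $u_i$ orthogonal to $e_i$. By minimality, $t=(t_i)$ is orthogonal to the infinitesimal rotations $(v\times e_i)_i$.

Let $P$ be the hexahedron defined by the six points. We extend $G=G_Q$ by odd reflection, so that it is harmonic near $\partial Q$. On $\partial Q$ we put $g=|\nabla G|$. This function is even on each face and vanishes on the edges. Let $I$ be the integral of $g^2/(4\pi)$ over one face.

If $h$ is harmonic in $P$ with boundary values $G$, then $R(P)-M=h(0)$. Green's formula turns this into
$$R(P)-M=\mathcal D_P(h)-\mathcal D_{P\setminus Q}(G)+\mathcal D_{Q\setminus P}(G).$$
The $i$-th face of $P$ is a graph over the plane of the $i$-th face of $Q$, with height
$$\tfrac12\varepsilon_i-t_i\cdot z+\tfrac14|t_i|^2+O(\tau^3).$$
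The function $|\nabla G|^2$ is even across the faces of $Q$, and it is $O(\tau^2)$ within distance $C\tau$ of the edges. So the last two terms add up to $-I\sum(\frac12\varepsilon_i+\frac14|t_i|^2)+O(\tau^3)$.

To treat the first term, we pull $h$ back by the trilinear map $Q\to P$ which takes vertices to vertices. This changes Dirichlet integrals by a factor $1+O(\tau)$. The boundary values become $g\,(t_i\cdot z-\frac12\varepsilon_i)+O(\tau^2)$, with the error measured in the Lipschitz norm. Comparison with the dilates of $Q$ shows that $I=M/3$. Hence
$$R(P)-M=-\frac M6\sum_i\varepsilon_i-\mathcal B(t)+O\Big(\tau\sum_i\varepsilon_i+\tau^3\Big),\qquad\mathcal B(t)=\frac I4\sum_i|t_i|^2-\mathcal D_Q(h_t).\tag{3.10}$$
Here $h_t$ is harmonic in $Q$, with boundary values $g\,t_i\cdot z$ on the $i$-th face. The expansion did not use the minimality of the frame. Applied to rotated cubes, it shows that $\mathcal B$ vanishes on infinitesimal rotations.

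*Step 2: $\mathcal B$ is positive on their orthogonal complement.* For $j\ne k$, let $N_{jk}$ be the function $h_t$ for $t_{\pm j}=\pm e_k$, and $S_{jk}$ the one for $t_{\pm j}=e_k$, all other $t_i$ being zero. By parity, $\mathcal B$ splits into three blocks equivalent to $\{N_{12},N_{21}\}$ and three blocks equivalent to $\{S_{13},S_{23}\}$. Put
$$\nu=\mathcal D_Q(N_{12}),\qquad\nu'=-\mathcal D_Q(N_{12},N_{21}),\qquad\varsigma'=-\mathcal D_Q(S_{13},S_{23}).$$
The combination $N_{12}-N_{21}$ is a rotation, so $I=2\nu+2\nu'$. The value of $\mathcal B$ on $N_{12}+N_{21}$ is thus $4\nu'$. The function $\operatorname{sign}(z_1)N_{13}$ has the same boundary values as $S_{13}$, so $\mathcal D_Q(S_{13})\le\nu$. Hence the values of $\mathcal B$ on $S_{13}\pm S_{23}$ are at least $2(\nu'-|\varsigma'|)$. It suffices to prove $\nu'>|\varsigma'|$.

By Green's formula, $4\pi\nu'$ is the integral of $-N_{21}\partial_nN_{12}$ over the faces $z_2=\pm\frac12$. Similarly, $4\pi\varsigma'$ is the integral of $-S_{23}\partial_nS_{13}$ over these faces. We apply the maximum principle in $Q\cap\{z_1,z_2>0\}$ and in $Q\cap\{z_3>0\}$, respectively. It shows that $\nu'$ and $\varsigma'$ are nonnegative, and that they increase if $g$ is replaced by a larger function with the same symmetries.

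In coordinates $(x,y)$ on a face, we compare $g$ with $g_0=\cos\pi x\cos\pi y$. For even $k>0$, the coefficient of $\sin k\pi x$ in $x\cos\pi x$ is $(-1)^{k/2+1}b_k$, where $b_k=8k/(\pi^2(k^2-1)^2)$. Separation of variables gives, for $g_0$ in place of $g$,
$$4\pi\nu'_0=2\sum_{k,l}\frac{kl\,b_kb_l}{1+k^2+l^2}>0.0329,\qquad4\pi\varsigma'_0=2\sum_k\frac{b_k^2}{k^2+2}<0.0109 .$$
It also gives
$$g(x,y)=8\pi\sum_{j,k>0\text{ odd}}\frac{\cos j\pi x\,\cos k\pi y}{\cosh(\frac\pi2\sqrt{j^2+k^2})}.$$

The heat kernel of $Q$ is a product. So $g$ is a positive superposition of functions $K_s(x)K_s(y)$, where $K_s$ is the Dirichlet heat kernel of $(-\frac12,\frac12)$ with pole $0$. By Jacobi's product formula, $K_s(x)/\cos\pi x$ is a positive multiple of
$$\prod_{l\ge1}(1+2q^{2l}\cos2\pi x+q^{4l}),\qquad q=e^{-4\pi^2s},$$
which decreases in $|x|$. Hence $g/g_0$ is largest at the centre of the face and smallest at its corners. There the series for $g/(8\pi g_0)$ takes the values $0.2466\ldots$ and $0.154\ldots$. Therefore
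$$\frac{\nu'}{\varsigma'}\ge\Big(\frac{0.154}{0.247}\Big)^2\,\frac{0.0329}{0.0109}>1 .$$

*Step 3: The corners.* The cell $P(Y)$ is obtained from $P$ by removing points within distance $\varrho=C(\xi+\tau)$ of the vertices. As $P$ is convex, $|\nabla G_P|\le C$ near $\partial P$. Let $\zeta$ be a cutoff which equals $1$ on these neighbourhoods, is supported in twice larger ones, and satisfies $|\nabla\zeta|\le C/\varrho$. We use (1.1) with $v=|\cdot|^{-1}-(1-\zeta)G_P$ and obtain
$$R(Y)\le R(P)+\mathcal D(\zeta G_P)\le R(P)+C\varrho^3.$$
Since $M/6>\frac14$, the lemma follows from (3.10) and Step 2 when $\tau_0$ is small. ∎

### 3.7 Proof of Theorem 2.1

Let $\eta>0$ be a small absolute constant, and set $\lambda_0=\sqrt2/(1+\eta^3)$. The configuration $\tilde X=(\sqrt2/\lambda)X$ is $\sqrt2$-admissible. The bonds and the quantities $\delta_c$, $\varepsilon_{ca}$, $\Delta_x$, $t_{ca}$, $\beta_c$ now refer to $\tilde X$, while $R_x$ and $d(x)$ refer to $X$. Scaling shows that $R_x$ exceeds its value in $\tilde X$ by at most $2\eta^3$. A cation which is crowded in $\tilde X$ is also crowded in $X$.

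We call a cation *calm* if $\Delta_c\le\eta^2$, and an anion calm if $\Delta_a\le\eta$. Let $\mathcal N$ be the number of ions which are not calm. By Lemma 3.7 and Proposition 3.10, a calm ion satisfies the hypotheses of Lemma 3.12 with
$$\tau=d(x)\le C\eta,\qquad\xi=\xi_x\le C\eta,$$
where we take $\xi_x$ as small as possible.

Suppose that all ions within distance $3$ of $x$ are calm, and let $\bar d$ be their largest defect. We claim that $\xi_x\le C\bar d$. If $x$ is an anion, this follows from (3.7) and the $32$ triangles in the proof of Proposition 3.10, because all edges of its six octahedra have length $\sqrt2+O(\bar d)$ in $X$.

If $x$ is a cation, let $a$ be one of its vertices. By Lemma 3.8(3), every other anion within distance $\sqrt2$ of $a$ is joined to $a$ by an edge of a calm cation. So every other anion is at distance at least $\sqrt2-C\bar d$ from $a$. Applying (3.7) to the faces of the octahedron of $x$ proves the claim.

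A ball of radius $3$ contains a bounded number of calm ions. We conclude that
$$\sum_{x\text{ calm}}\xi_x^3\le C\sum_{x\text{ calm}}d(x)^3+C\eta^3\mathcal N.\tag{3.11}$$

We now replace $t_{ca}$ by $\mu$ on all bonds of calm cations. This changes each such transfer by at most $C\eta^2$. Let $\Psi'_x$ be defined like $\Psi_x$, using the modified transfers and the Robin constants of $X$. The transfers still cancel in the sum, so Lemma 3.1 gives
$$2\mathcal E[X]+2Mn\ge-\sum_x\Psi_x'.$$

For ions which are not calm, Proposition 3.11 yields
$$\Psi_c'\le-c_0\eta^2+2\eta^3,\qquad\Psi_a'\le-c_0\eta+C\eta^2 .$$
For a calm cation, $\Psi'_c=R_c-M$. For a calm anion, $\Psi'_a=R_a-M+\sum(\mu-t_{ca})$, where the sum runs over its bonds to cations which are not calm. By convexity of $w$ and since $\delta_c\geq\varepsilon_{ca}$,
$$\mu-t_{ca}\le\Big(\frac m6-64.6\kappa\Big)\varepsilon_{ca}\le0.156\,\varepsilon_{ca}\le\tfrac14(|c-a|-1)+\eta^3,$$
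where the last distance is measured in $X$. The first term on the right is absorbed by the linear term of Lemma 3.12. The second occurs at most $6\mathcal N$ times.

Summing over all ions and using (3.11), we obtain
$$\sum_x\Psi'_x\le-(c_1-C\eta)\sum_{x\text{ calm}}d(x)^2-(c_0\eta^2-C\eta^3)\,\mathcal N$$
for small $\eta$. We fix $\eta$ so that both brackets are positive. Since $d\le1$, the theorem follows. ∎

### 3.8 Proof of Theorems 2.2 and 2.3

We first show that *a nonempty $\lambda$-admissible configuration with $d\equiv0$ is a rock-salt crystal.* In $\tilde X$, all cations are regular, and each anion has $n_a=6$ and $D_a\le36\eta^3\le\frac1{29}$. Two cations at the same anion are at least $\sqrt2$ apart, so they do not form a face pair. Hence all anions are octahedral.

We apply (3.8) in $X$ to an edge pair. It reads $(c-a)\cdot(c'-a)=\frac12|E|^2$, and the left-hand side is $0$ or $-1$. So $E=0$, that is, $c'-a=a'-c$. It follows that neighbouring ions have the same frame, and hence $X$ contains a rock-salt crystal. Every point of space lies within $\sqrt3/2$ of that crystal, so $d\equiv0$ excludes any further ion.

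*Proof of Theorem 2.2.* By Theorem 2.1, the energy per pair is at least $-M$, and equality forces $d\equiv0$. Rock salt attains this value. ∎

*Proof of Theorem 2.3.* (1) The lower bound is Theorem 2.1. For the upper bound, let $4k^3\le n<4(k+1)^3$. Take a rock-salt cube with $(2k)^3$ ions, and use (3.1) with $\Omega_x=x+Q$. The double sum vanishes, and $\omega$ is carried by the six sides of the cube.

On each side, $\omega$ is a sum of $k^2$ translates of a measure on a $2\times2$ block, which has zero charge and zero dipole moment. The interaction of two blocks decays like the fifth power of their distance. Hence each side has Coulomb energy $O(k^2)$, and $\int U^\omega d\omega\le Ck^2$ by the Cauchy–Schwarz inequality. We place the remaining $O(k^2)$ pairs far away as isolated dipoles.

(2) We claim that there is $j=j(r,\varepsilon,\lambda)$ such that the conclusion holds at $x$ whenever $d\le1/j$ on all ions in $x+B_j$. Otherwise we take counterexamples centred at $0$ with $j\to\infty$. Their ions in $B_j$ are uniformly separated, so a subsequence converges locally to an admissible configuration with $d\equiv0$. The limit is a rock-salt crystal, which is a contradiction.

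By Theorem 2.1, at most $j^2(\mathcal E[X]+Mn)/c_*$ ions have $d>1/j$. Each of them lies within distance $j$ of at most $Cj^3$ ions with $d<1$, since the latter are separated. This bounds the number of exceptional ions. ∎

## References

1. C. Bandle, M. Marcus, Radial averaging transformations with various metrics, *Pacific J. Math.* 46 (1973).
2. J. R. Baxter, Inequalities for potentials of particle systems, *Illinois J. Math.* 24 (1980).
3. F. Bertaut, L'énergie électrostatique de réseaux ioniques, *J. Phys. Radium* 13 (1952).
4. L. Bétermin, M. Faulhuber, H. Knüpfer, On the optimality of the rock-salt structure among lattices with charge distributions, arXiv:2004.04553.
5. L. Bétermin, H. Knüpfer, On Born's conjecture about optimal distribution of charges for an infinite ionic crystal, arXiv:1704.02887.
6. L. Bétermin, H. Knüpfer, F. Nolte, Note on crystallization for alternating particle chains, arXiv:1804.05743.
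7. X. Blanc, M. Lewin, The crystallization conjecture: a review, *EMS Surv. Math. Sci.* 2 (2015).
8. M. Born, Über elektrostatische Gitterpotentiale, *Z. Phys.* 7 (1921).
9. J. M. Borwein, M. L. Glasser, R. C. McPhedran, J. G. Wan, I. J. Zucker, *Lattice Sums Then and Now*, Cambridge University Press, 2013.
10. L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.
11. L. Flatley, F. Theil, Face-centered cubic crystallization of atomistic configurations, *Arch. Ration. Mech. Anal.* 218 (2015).
12. M. Friedrich, L. Kreutz, Finite crystallization and Wulff shape emergence for ionic compounds in the square lattice, arXiv:1903.00331.
13. T. Hales, *Dense Sphere Packings: A Blueprint for Formal Proofs*, Cambridge University Press, 2012, Chapter 6.
14. D. Hunter, An upper bound for the probability of a union, *J. Appl. Probab.* 13 (1976).
15. A.-P. Hynninen, M. E. Leunissen, A. van Blaaderen, M. Dijkstra, CuAu structure in the restricted primitive model and oppositely charged colloids, *Phys. Rev. Lett.* 96 (2006), 018303.
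16. L. Kreutz, T. Ziereis, The charge dependent hard-sphere model: Polycrystals as low-energy configurations, arXiv:2609.21508.
17. E. H. Lieb, H.-T. Yau, The stability and instability of relativistic matter, *Comm. Math. Phys.* 118 (1988).
18. C. B. Muratov, M. Novaga, BCC optimality for the three-dimensional Coulomb lattice energy, arXiv:2610.29732.
19. C. B. Muratov, T. M. Simon, Wigner crystallization in the plane, arXiv:2612.00414.
20. O. R. Musin, A. S. Tarasov, The strong thirteen spheres problem, *Discrete Comput. Geom.* 48 (2012); arXiv:1002.1439.
21. L. Onsager, Electrostatic interaction of molecules, *J. Phys. Chem.* 43 (1939).
22. OpenAI, Universal optimality of the triangular lattice, preprint, 2026, github.com/openai/math.
23. L. Pauling, The principles determining the structure of complex ionic crystals, *J. Amer. Chem. Soc.* 51 (1929).
24. M. Petrache, S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn–Kumar conjecture, *Proc. Amer. Math. Soc.* 148 (2020).
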